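# The critical curve of percolation with a defect plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider bond percolation on $\mathbb Z^d$ with density $\sigma$ on an $s$-dimensional coordinate plane, $2\le s<d$, and density $p$ elsewhere. For $0<p<p_c(d)$ we prove that the critical curve $\sigma^*(p)$ is locally bi-Lipschitz, that the transition is sharp in $\sigma$ alone, and that there is no infinite cluster on the curve. Above the curve, finite clusters have tail $\exp(-\Theta(n^{(s-1)/s}))$. In high dimensions we extend continuity and absence of critical percolation to $p=p_c(d)$. We also show that the Newman–Wu conjecture $\sigma^*(p_c(d))>p_c(d)$ is false in high dimensions when $d-s\le2$.

## 1. Introduction

Let $2\le s<d$ and $H=\mathbb Z^s\times\{0\}^{d-s}$. Edges with both endpoints in $H$ are *$H$-edges*, and all others are *bulk edges*. Under $P_{p,\sigma}$, edges are open independently, with probability $\sigma$ for $H$-edges and $p$ for bulk edges. Let $\mathcal C$ be the cluster of the origin, write $p_c=p_c(d)$, and put
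$$\theta(p,\sigma)=P_{p,\sigma}(|\mathcal C|=\infty),\qquad \chi(p,\sigma)=E_{p,\sigma}|\mathcal C|,\qquad \sigma^*(p)=\inf\{\sigma:\theta(p,\sigma)>0\}.$$

### Previous results

Iliev, Janse van Rensburg and Madras [IJM] showed that $\sigma^*=0$ on $(p_c,1]$. For $p<p_c$ they showed that $p_c\le\sigma^*(p)\le p_c(s)$, and that $\sigma^*(p+\delta)\le\sigma^*(p)-c\delta^3$ for small $\delta>0$. Their Theorem 1 states that
$$\chi(p,\sigma)=\infty\quad\Longrightarrow\quad\theta(p+\Delta,\sigma+\Delta)>0\ \text{ for all small }\Delta>0. \tag{1}$$
They proved that $|\mathcal C|$ has an exponential tail when $\chi<\infty$. In the surface supercritical phase they obtained
$$P(n\le|\mathcal C|<\infty)\ge c\exp\big(-Cn^{(s-1)/s}(\log n)^{2(d-s)}\big),$$
and conjectured that this is essentially optimal. They left the continuity of $\sigma^*$ on $[0,p_c)$ open.

De Lima, Martineau, Sanna and Valesin [LMSV] proved that the infinite cluster is unique when $p\ne p_c$, that $\{\chi<\infty\}$ is open, and that $\sigma^*$ is continuous at $0$. They also proved a slab approximation theorem in which both parameters must be increased. They too state continuity as an open problem.

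Newman and Wu [NW] conjectured that $p_c<\sigma^*(p_c)<p_c(s)$ whenever $2\le s<d$. They proved this for large $d$ and $s\le d-3$.

For homogeneous percolation, $\theta(p_c,p_c)=0$ is now known in every dimension, through the reduction of Kozma and Nitzan [KN] and the proof of their inequality [Le, OA, Go]. Pei [Pe] extended this to fast-decaying long-range models. Sharp upper bounds for finite supercritical clusters are due to Kesten and Zhang [KZ] on $\mathbb Z^d$, and to Diskin et al. [DERST] on transitive graphs. These theorems do not cover the defect model, which is not quasi-transitive.

### New results

**Theorem 1.** Let $2\le s<d$ and $0<p_0<p_1<p_c$. There is $K<\infty$ such that
$$K^{-1}(p'-p)\le\sigma^*(p)-\sigma^*(p')\le K(p'-p)\qquad(p_0\le p\le p'\le p_1).$$
Consequently $\sigma^*$ is continuous on $[0,p_c)$, and for every $p<p_c$,
$$\chi(p,\sigma)<\infty\iff\sigma<\sigma^*(p).$$

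Thus, for $p<p_c$, there is no need to increase $p$ in (1).

**Theorem 2.** Let $2\le s<d$ and $0<p<p_c$.

(a) $\theta(p,\sigma^*(p))=0$.

(b) If $\sigma>\sigma^*(p)$, then $P_{p,\sigma}$ percolates in $\mathbb Z^2\times[-L,L]^{d-2}$ for some $L$.

(c) If $\sigma^*(p)<\sigma<1$, there are $c,C>0$ such that, for all large $n$,
$$e^{-Cn^{(s-1)/s}}\le P_{p,\sigma}(n\le|\mathcal C|<\infty)\le e^{-cn^{(s-1)/s}}.$$

**Theorem 3.** There is $d_0$ such that the following hold for all $d\ge d_0$ and $2\le s<d$.

(a) The restriction of $\sigma^*$ to $[0,p_c]$ is continuous, and $\theta(p_c,\sigma^*(p_c))=0$.

(b) As $\varepsilon\downarrow0$,
$$\sigma^*(p_c-\varepsilon)-p_c\asymp\begin{cases}\sqrt\varepsilon,&s=d-1,\\ 1/\log(1/\varepsilon),&s=d-2.\end{cases}$$
In particular $\sigma^*(p_c)=p_c$ in both cases, so the Newman–Wu conjecture is false.

Together with [NW], this shows that for large $d$ one has $\sigma^*(p_c)>p_c$ exactly when $d-s\ge3$. We do not compute $d_0$, and we do not settle the endpoint $p=p_c$ in low dimensions.

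### Notation and tools

Let $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$ and $\partial\Lambda_r=\Lambda_r\setminus\Lambda_{r-1}$. A *bulk cluster* is a component of the graph of open bulk edges. The cluster $\mathcal C$ is the union of the bulk clusters of the vertices of $\mathcal C\cap H$. Hence, when bulk clusters are finite, $\mathcal C$ is infinite exactly when $\mathcal C\cap H$ is.

We use the Harris, BK and tree-graph inequalities, Russo's formula, and the exponential tail of homogeneous subcritical cluster sizes; see [Gr]. We also use Reimer's extension of BK to arbitrary events [Re].

The Kozma–Nitzan inequality [Go, Theorem 1] applies to independent percolation on any finite graph, with arbitrary edge probabilities in $[0,1]$. For vertices $o,g$ and a nonempty vertex set $A$, it states that $P(o\leftrightarrow A,\,o\leftrightarrow g)\ge P(o\leftrightarrow A)\min_{a\in A}P(a\leftrightarrow g)$. Hence
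$$P(o\leftrightarrow A,\ o\not\leftrightarrow g)\le\max_{a\in A}P(a\not\leftrightarrow g). \tag{2}$$
Theorems 1 and 3(b) do not use (2).

## 2. Proof of Theorem 1

We compare the derivatives in $p$ and $\sigma$, following Aizenman and Grimmett [AG]. The difficulty is that a pivotal edge may be arbitrarily far from $H$, so a direct local modification is too expensive. We first move the pivotal edge near $H$, using a resampling idea of Cerf [Ce].

We work in the rectangle $\Pi=[p_0,p_1]\times[p_c/2,(1+p_c(s))/2]$, and all constants are uniform on $\Pi$. In this section $|x-y|$ denotes graph distance. Since $p_1<p_c$, there is $\alpha>0$ such that, on $\mathbb Z^d$ and on all large tori,
$$P(x\leftrightarrow y\text{ by bulk edges})\le Ce^{-3\alpha|x-y|}. \tag{3}$$

**Lemma 4.** There is $\ell$ such that every $(p,\sigma)\in\Pi$ with $\theta(p,\sigma)>0$ satisfies
$$P_{p,\sigma}\big(0\leftrightarrow2\ell e_1\text{ in }\Lambda_\ell\cup(2\ell e_1+\Lambda_\ell)\big)>e^{-2\alpha\ell}. \tag{4}$$

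*Proof.* Let $q=\sup_xP(x\leftrightarrow x+\partial\Lambda_{2\ell})$. By BK,
$$\sup_xP(x\leftrightarrow\infty)\le q\,|\partial\Lambda_{2\ell}|\sup_xP(x\leftrightarrow\infty),$$
so $q\ge1/|\partial\Lambda_{2\ell}|$. A path from $x$ to $x+\partial\Lambda_{2\ell}$ either reaches $x+\partial\Lambda_\ell$ by bulk edges or visits $H\cap(x+\Lambda_\ell)$. Thus
$$q\le Ce^{-c\ell}+(2\ell+1)^sP(0\leftrightarrow\partial\Lambda_\ell).$$
For large $\ell$, some $z\in\partial\Lambda_\ell$ therefore has $P(0\leftrightarrow z\text{ in }\Lambda_\ell)\ge\ell^{-3d}$.

By (3), none of the last $d-s$ coordinates of $z$ equals $\pm\ell$. By symmetry we may assume $z_1=\ell$. Reflection in $\{x_1=\ell\}$ and Harris's inequality show that the left side of (4) is at least $\ell^{-6d}$, which suffices for large $\ell$. ∎

Fix this $\ell$, and let $\mathcal U\subset\Pi$ be the relatively open set where (4) holds. Consider the model on the torus $(\mathbb Z/n\mathbb Z)^d$, with $n$ large. For $g\in H\setminus\{0\}$ put $u_n=P_{p,\sigma}(0\leftrightarrow g)$.

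**Lemma 5.** There is $K$, independent of $n$ and $g$, such that $K^{-1}\partial_\sigma u_n\le\partial_pu_n\le K\partial_\sigma u_n$ on $\mathcal U$.

*Proof.* Let $I(e)$ be the probability that $e$ is closed and pivotal for $\{0\leftrightarrow g\}$. By Russo's formula, we must compare the sums of $I$ over bulk edges and over $H$-edges.

*Step 1: from bulk edges to pairs of points of $H$.* For distinct $x,y\in H$ let
$$E_{xy}=\{0\leftrightarrow x,\ y\leftrightarrow g,\ 0\not\leftrightarrow g\}.$$
Suppose $ab$ is closed and pivotal, with $0\leftrightarrow a$ and $g\leftrightarrow b$. Take open self-avoiding paths from $0$ to $a$ and from $g$ to $b$, and let $x$ and $y$ be their last vertices in $H$. The initial parts of these paths, together with all closed edges, witness $E_{xy}$. The remaining parts are disjoint bulk connections. Reimer's inequality and (3), summed over $ab$, give
$$\sum_{e\text{ bulk}}I(e)\le C\sum_{x\ne y\in H}e^{-2\alpha|x-y|}P(E_{xy}). \tag{5}$$

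*Step 2: from pairs to edges near $H$.* Join $x$ to $y$ by a shortest path in $H$ made of at most $s$ straight segments. Let $R_{xy}$ be its $\ell$-neighbourhood in the sup norm. Divide each segment into pieces of length $2\ell$ and fewer than $2\ell$ remaining edges. By (4) and Harris's inequality,
$$P(x\leftrightarrow y\text{ in }R_{xy})\ge ce^{-\alpha|x-y|}.$$

On $E_{xy}$, condition on the vertex sets $X,X'$ of the clusters of $0$ and $g$. Consider the event that some path in $R_{xy}$ joins $X$ to $X'$, has its interior vertices outside $X\cup X'$, and has all edges open except possibly the first and last. For fixed $X,X'$, this event contains $\{x\leftrightarrow y\text{ in }R_{xy}\}$ and depends only on edges not touching $X\cup X'$. Its conditional probability is therefore at least $ce^{-\alpha|x-y|}$.

If such a path is a single edge, that edge is closed and pivotal. Otherwise, opening its first edge makes its last edge closed and pivotal. There are at most $C|x-y|$ choices for the first edge, so
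$$P(E_{xy})\le C|x-y|e^{\alpha|x-y|}\sum_{e\subset R_{xy}}I(e).$$
Call an edge *low* if both endpoints are within sup-distance $\ell$ of $H$. All edges of $R_{xy}$ are low, and a given edge lies in $R_{xy}$ for at most $Cj^{2s}$ pairs with $|x-y|=j$. Hence (5) is at most $C\sum_{e\text{ low}}I(e)$.

*Step 3: a bounded modification.* Let $e$ be low. Take a cube $\Lambda$ centred at the projection onto $H$ of an endpoint of $e$. Choose its radius in $\{\ell+1,\ell+2,\ell+3\}$ so that neither $0$ nor $g$ is on its inner vertex boundary. We claim that
$$I(e)\le CI(f)\quad\text{for every edge }f\subset\Lambda. \tag{6}$$

Start with $e$ closed and pivotal, and close every edge touching $\Lambda$. If $0\notin\Lambda$, then $0$ is still connected to some $a\notin\Lambda$ that has a neighbour $a'\in\Lambda$. If $0\in\Lambda$, put $a=a'=0$. Define $b,b'$ in the same way from $g$.

We can arrange that $a'\ne b'$. Indeed, if $a'=b'$, then $0,g\notin\Lambda$, and $a=a'+u$, $b=a'+v$ for orthogonal unit vectors $u,v$. The vertex $z=a-v$ lies outside $\Lambda$ and is adjacent to both $a$ and $z'=a'-v\in\Lambda$. If $z\leftrightarrow g$, replace $(b,b')$ by $(z,z')$. Otherwise open $az$ and replace $(a,a')$ by $(z,z')$.

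The cube is 2-connected, so it contains a self-avoiding path from $a'$ to $b'$ through $f$. Open this path except for $f$, and open $aa'$ and $bb'$ when these are edges. Now $f$ is closed and pivotal. Only edges within a bounded distance of $e$ were changed, which proves (6).

Taking $f$ to be an $H$-edge and using Steps 1 and 2 gives $\partial_pu_n\le K\partial_\sigma u_n$. Taking $e$ to be an $H$-edge and $f$ a bulk edge gives the other inequality. ∎

*Proof of Theorem 1.* Let $\gamma$ be a segment in $\Pi$ with direction $(-1,K)$ or $(K,-1)$, and suppose $\theta_0:=\theta(\gamma(0))>0$. If $\gamma([0,t))\subset\mathcal U$, Lemma 5 gives $u_n(\gamma(t))\ge u_n(\gamma(0))$. Letting $n\to\infty$, we obtain on $\mathbb Z^d$
$$P_{\gamma(t)}(0\leftrightarrow\partial\Lambda_{\|g\|_\infty})\ge P_{\gamma(0)}(0\leftrightarrow g)\ge\theta_0^2.$$
The last inequality uses uniqueness [LMSV] and Harris's inequality. Letting $g\to\infty$ gives $\theta(\gamma(t))\ge\theta_0^2$, so $\gamma(t)\in\mathcal U$ by Lemma 4. Since $\mathcal U$ is relatively open, $\gamma$ never leaves it, and $\theta>0$ along all of $\gamma$.

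Starting short segments just above the critical curve gives both inequalities of the theorem when $p'-p$ is small. Subdivision gives them in general. Continuity at $0$ is in [LMSV].

If $\sigma<\sigma^*(p)$, continuity gives $\sigma+\Delta<\sigma^*(p+\Delta)$ for small $\Delta$. Thus $\chi(p,\sigma)<\infty$ by (1). The converse holds because $\{\chi<\infty\}$ is open [LMSV]. ∎

## 3. A finite-size criterion

Sections 3 and 4 adapt the renormalisation scheme of [GM, KN, OA]; see also [Pe]. Here seeds are useful only on $H$, whereas a cluster can enter a box far from $H$. We therefore measure progress by the number of vertices reached in $H$, using a gluing lemma that involves no geometry.

A *block* is a copy of $B=\Lambda_m\cap H$ whose internal edges have probability $\sigma$.

**Lemma 6.** Given $m$ and $\sigma,\varepsilon\in(0,1)$, there is $k_0$ with the following property. Consider independent percolation on a finite graph containing a family $\mathcal B$ of disjoint blocks and two further vertices $o,g$. Suppose $P(b\not\leftrightarrow g)\le\varepsilon^2$ for all $b\in\mathcal B$. If $J$ is the number of blocks of $\mathcal B$ meeting the cluster of $o$, then
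$$P(J\ge k_0,\ o\not\leftrightarrow g)\le6\varepsilon.$$

*Proof.* Let $\nu$ be the number of edges in a block, and put $\rho=\sigma^\nu$. Choose $N$ so that $P(\mathrm{Bin}(n,\rho)\le n\rho/2)\le\varepsilon$ for all $n\ge N$.

Fix $I\subset\mathcal B$, and let $\omega_I$ be the states of the internal edges of its blocks. Let $\mathcal N_I$ be the set of blocks of $I$ reached from $o$ without using these edges. It is independent of $\omega_I$.

Call $b\in I$ a *seed* if all its internal edges are open. A seed is *good* if $P(b\not\leftrightarrow g\mid\omega_I)\le\varepsilon$. The event $\{b\not\leftrightarrow g\}$ does not depend on the internal edges of $b$. By Markov's inequality, $b$ is a seed that is not good with probability at most $\rho\varepsilon$.

Given $\mathcal N_I$ of size $n\ge N$, the probability that it contains no good seed is therefore at most
$$\varepsilon+\frac{n\rho\varepsilon}{n\rho/2}=3\varepsilon.$$
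Apply (2) conditionally on $\omega_I$, with $A$ the union of the good seeds. This gives
$$P(|\mathcal N_I|\ge N,\ o\not\leftrightarrow g)\le4\varepsilon. \tag{7}$$

Now include each block in $I$ independently with probability $a$. Let $J_I$ count the blocks of $I$ meeting the cluster of $o$. Given the edges, $J_I$ has law $\mathrm{Bin}(J,a)$. If all internal edges of the blocks of $\mathcal N_I$ are closed, then $J_I=|\mathcal N_I|$. Thus
$$P(1\le|\mathcal N_I|<N)\le(1-\sigma)^{-\nu N}P(1\le J_I<N).$$
The beta integral gives $\int_0^1P(\mathrm{Bin}(j,a)=i)\,da/a=1/i$ for $1\le i\le j$. Consequently
$$\int_0^1P(1\le|\mathcal N_I|<N)\,\frac{da}a\le N(1-\sigma)^{-\nu N}.$$
So there is $a_0>0$, depending only on $m,\sigma,\varepsilon$, such that $P(1\le|\mathcal N_I|<N)\le\varepsilon$ for some $a\ge a_0$. Use this $a$.

Finally, $\mathcal N_I=\emptyset$ implies $J_I=0$. Hence $P(J\ge k_0,\ \mathcal N_I=\emptyset)\le(1-a_0)^{k_0}$, which is at most $\varepsilon$ for large $k_0$. Add these two bounds to (7). ∎

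Let $\pi(r)$ be the probability that some open self-avoiding path of bulk edges starts at $0$, meets $\partial\Lambda_r$, and ends in $H$. We use the following condition on $p$:

**(E)** Bulk clusters are almost surely finite, and $r^s\pi(r)\to0$ as $r\to\infty$.

It holds for every $p<p_c$, by exponential decay. Through Proposition 10, we assume that $p,\sigma\in(0,1)$, that (E) holds, and that $\theta(p,\sigma)>0$.

For $i\le s$ and $\tau\in\{\pm1\}^s$, define the *piece*
$$F_{i,\tau}=\{y\in H:\ 0\le\tau_jy_j\le r\text{ for all }j\le s,\ \ \tau_iy_i\ge r/2\}.$$

**Lemma 7.** For every $\varepsilon\in(0,1)$ there is $m$ such that the following holds for every $k'$, all sufficiently large $r$, and every piece $F$:
$$P(\text{at least }k'\text{ vertices of }F\text{ are connected to }B\text{ in }\Lambda_{2r})\ge1-\varepsilon^2/2.$$

*Proof.* Put $\varepsilon'=(\varepsilon^2/2)^{s2^s}$ and $j=s2^sk'$. By ergodicity under translations along $H$, choose $m$ with $P(B\leftrightarrow\infty)>1-\varepsilon'$. On this event there is almost surely an open self-avoiding path from $B$ to $H\setminus\Lambda_r$. Stop it at its first visit to that set.

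By (E), with probability tending to one, no open self-avoiding bulk path from $H\cap\Lambda_r$ to $H$ reaches sup-distance $\lfloor r/(4j)\rfloor$ from its starting point. In that case our path stays in $\Lambda_{2r}$, and its successive visits to $H$ are at sup-distance at most $r/(4j)$. It therefore visits at least $j$ vertices $y\in H$ with $r/2\le\|y\|_\infty\le r$. At least $k'$ of these lie in one piece.

For large $r$, the union of the $s2^s$ events in the statement thus has probability at least $1-\varepsilon'$. They are increasing and have equal probabilities. Harris's inequality for their complements finishes the proof. ∎

For $v\in H$ define the *cell* $Q_v=2Lv+[-L,L)^d$. Write $\mathcal C(O)$ for the union of the clusters meeting a set $O$.

**Proposition 8.** For every $\eta\in(0,1)$ there are positive integers $k,L$, sets $A_v\subset Q_v$ with $|A_v|\ge k$, and a neighbourhood $\mathcal V\subset(0,1)^2$ of $(p,\sigma)$ with the following property. Let $v,w\in H$ be adjacent. Let $\mathbf P$ be any independent bond percolation on $\mathbb Z^d$ that agrees inside $Q_v\cup Q_w$ with $P_{p',\sigma'}$, for some $(p',\sigma')\in\mathcal V$. Then, for every finite $O$,
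$$\mathbf P\big(|\mathcal C(O)\cap A_v|\ge k,\ |\mathcal C(O)\cap A_w|<k\big)\le\eta. \tag{8}$$

*Proof.* Put $n=16s(3s^2+4)$ and $\varepsilon=\eta/(14n)$. Choose $m$ by Lemma 7, and then $k_0$ by Lemma 6. Put $k=k_0|B|$ and $h=\varepsilon/k$, and choose $k'$ with $(1-h)^{k'}\le\varepsilon^2/2$. Take $r$ large and put $L=(3s^2+4)r$. For $z\in\mathbb R^s\times\{0\}$ let
$$A(z)=\{y\in H:\|y-z\|_2\le3s^2r\},\qquad A_v=A(2Lv).$$
Let $z_0=2Lv,\dots,z_n=2Lw$ be equally spaced, so that their spacing is $r/(8s)$. Tile $H$ by translates of $B$.

Suppose a tile $x+B$ meets $A(z_j)$, where $j<n$. For large $r$ we have $x+\Lambda_{2r}\subset Q_v\cup Q_w$, and $u=x-z_{j+1}$ satisfies $\|u\|_2\le3s^2r+r/(4s)$. Choose $i$ maximising $|u_i|$, and signs with $\tau_lu_l\le0$ for all $l$. For $y\in F_{i,\tau}$,
$$\|u+y\|_2^2\le\|u\|_2^2-\frac rs\|u\|_2+sr^2.$$
If $\|u\|_2\ge2s^2r$, the right side is at most $(\|u\|_2-r/(4s))^2$. Otherwise $\|u+y\|_2\le2s^2r+\sqrt s\,r$. In both cases $x+F_{i,\tau}\subset A(z_{j+1})$.

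First let $(p',\sigma')=(p,\sigma)$, and restrict to a finite box containing $O\cup Q_v\cup Q_w$. Add a vertex $o$, joined to each vertex of $O$ with probability one. Add a vertex $g$, joined to each vertex of $A(z_{j+1})$ with probability $h$. The set $\mathcal C(O)$ still refers to the original edges.

By Lemma 7, each tile meeting $A(z_j)$ fails to connect to $g$ with probability at most $\varepsilon^2$. Lemma 6 and a union bound give, respectively,
$$\mathbf P(|\mathcal C(O)\cap A(z_j)|\ge k,\ o\not\leftrightarrow g)\le6\varepsilon,$$
$$\mathbf P(o\leftrightarrow g,\ |\mathcal C(O)\cap A(z_{j+1})|<k)\le hk=\varepsilon.$$
Summing over $j$ bounds the left side of (8) by $7n\varepsilon=\eta/2$. This bound persists as the finite box increases to $\mathbb Z^d$.

Finally, choose $\mathcal V$ so that the law of the finitely many edges inside $Q_v\cup Q_w$ changes by at most $\eta/2$ in total variation. ∎

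## 4. Proof of Theorem 2

Let $(Y_v)$ be site percolation on $\mathbb Z^s$ with density $1-\delta$. For finite $S$, let $N(S)$ count the vertices of $S$ having a neighbour that starts an infinite open path in $\mathbb Z^s\setminus S$.

**Lemma 9.** If $\delta>0$ is small enough, every finite nonempty $S$ satisfies
$$P\big(N(S)\ge|S|^{(s-1)/s}/(8s^2)\big)\ge1/2.$$

*Proof.* Let $S'$ be the union of $S$ and the finite open clusters of $\mathbb Z^s\setminus S$ adjacent to $S$. At most $2sN(S)$ open sites outside $S'$ are adjacent to $S'$.

Order $S$. Successively take its first point not yet enclosed by $\Gamma_1,\dots,\Gamma_{i-1}$, and let $\Gamma_i$ be the exterior vertex boundary, visible from infinity, of its component in $S'$. Each $\Gamma_i$ is connected when diagonal adjacency is allowed [Ti]. Each site belongs to at most $2s$ of these sets.

Put $t=\sum_i|\Gamma_i|$. By the Loomis–Whitney inequality, $\Gamma_i$ encloses at most $|\Gamma_i|^{s/(s-1)}$ sites. Hence $t\ge|S|^{(s-1)/s}$.

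Each contour encloses a point determined by the previous contours, so there are at most $C^t$ possible sequences of total size $t$. If $N(S)<t/(8s^2)$, their union contains at least $t/(4s)$ closed sites. The probability of this is at most $\sum_{t\ge1}C^t2^t\delta^{t/(4s)}$, which is at most $1/2$ for small $\delta$. ∎

Fix $\delta$ for which Lemma 9 holds in dimensions $2$ and $s$. Put $\zeta=\delta/4$, and apply Proposition 8 with $\eta=\zeta^2/(2s)$.

**Proposition 10.** For every $(p',\sigma')\in\mathcal V$, the origin connects to infinity in $\mathbb Z^2\times[-L,L)^{d-2}$ with positive $P_{p',\sigma'}$-probability. Moreover,
$$P_{p',\sigma'}(|\mathcal C|<\infty,\ |\mathcal C\cap H|\ge n)\le2e^{-cn^{(s-1)/s}}. \tag{9}$$

*Proof.* **The exploration.** Let $\mathbb S=\bigcup_{v\in H}Q_v$. For finite $R\subset H$, let $E(R)$ consist of all edges not contained in $\mathbb S$ and all edges contained in $\bigcup_{v\in R}Q_v$. Let $\mathcal C_R$ be the cluster of $0$ using open edges of $E(R)$.

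At each stage, exactly the edges of $E(R)$ have been revealed. Initially $R=\emptyset$. Conditionally on the revealed edges, call $w\notin R$

- *accessible* if $\mathcal C_{R\cup\{w\}}$ meets $Q_w$ with positive probability;
- *ready* if $|\mathcal C_{R\cup\{w\}}\cap A_w|\ge k$ with probability at least $1-\zeta$.

At each step, add to $R$ the first ready site in a fixed ordering. If there is none, add the first accessible site. If there is none of these either, stop.

A ready site $w$ stays ready until it is added, because no edge of $E(R\cup\{w\})\setminus E(R)$ is revealed before then. Every added cell is within distance one of $\mathcal C$, so an exploration that never stops forces $|\mathcal C|=\infty$. If it stops at $R$, no unrevealed edge touches $\mathcal C_R$. Then $\mathcal C=\mathcal C_R$ and $|\mathcal C\cap H|\le(2L)^s|R|$.

**Success probabilities.** The step adding $v$ *succeeds* if afterwards every neighbour of $v$ that has not been added is ready.

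Suppose $v$ is ready and $w\notin R$ is a neighbour. All edges inside $Q_v\cup Q_w$ are unrevealed. We may therefore apply (8) conditionally on the past, with $O=\{0\}$ and with edges outside $E(R\cup\{v,w\})$ declared closed. By Markov's inequality, the probability that $|\mathcal C_{R\cup\{v\}}\cap A_v|\ge k$ but $w$ is not ready after the step is at most $\eta/\zeta$. The step thus fails with conditional probability at most
$$\zeta+2s\eta/\zeta=\delta/2.$$

Now suppose only that $v$ is accessible. With conditional probability at least some constant $c_0\in(0,1/2]$, all newly revealed edges are open. Then $Q_v\subset\mathcal C_{R\cup\{v\}}$. Apply (8) with $O=A_v$ and all edges outside $Q_v\cup Q_w$ closed. By monotonicity and $\eta\le\zeta$, every neighbour $w\notin R$ is now ready. So every step succeeds with conditional probability at least $c_0$.

**A coupling.** Take independent variables $Y_v\sim\mathrm{Ber}(1-\delta)$, $Z_v\sim\mathrm{Ber}(c_0)$ and $U_v\sim\mathrm{Unif}[0,1]$. When $v$ is added, generate the new edges from the past and $(Y_v,Z_v,U_v)$, with their correct conditional law. We can do this so that the step succeeds whenever
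$$Z_v=1,\qquad\text{or}\qquad v\text{ is ready and }Y_v=1.$$
This is possible by the two bounds above, since $1-\delta(1-c_0)\le1-\delta/2$.

Call the step adding $v$ *exposed* if a neighbour of $v$ starts an infinite $Y$-open path outside $R\cup\{v\}$. If a step is exposed and $Z_v=1$, the exploration never stops. To see this, suppose there is a first later time with no ready site. All sites added in between were ready. The first site of the path not yet added then has a predecessor whose step succeeded. It is therefore ready, a contradiction.

Given the whole field $Y$ and the past, we know whether the next step is exposed, while its variable $Z_v$ is still $\mathrm{Ber}(c_0)$. Hence
$$P(\text{the exploration stops after at least }j\text{ exposed steps})\le(1-c_0)^j. \tag{10}$$

If it stops at $R$, it has had at least $N(R)$ exposed steps. Conditionally on stopping at a given $R$, the variables $(Y_v)_{v\notin R}$ retain their product law. Lemma 9 and (10) give
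$$P(\text{the exploration stops with }|R|\ge n)\le2(1-c_0)^{n^{(s-1)/s}/(8s^2)}.$$
This proves (9).

The first step is exposed with probability at least $1/2$, so the exploration continues forever with probability at least $c_0/2$. The same argument applies if we use only cells indexed by $\mathbb Z^2\times\{0\}$ and close all edges not contained in their union. This proves the slab statement. ∎

*Proof of Theorem 2.* If $\theta(p,\sigma^*(p))>0$, Proposition 10 gives percolation at some $\sigma<\sigma^*(p)$, a contradiction. This proves (a). Part (b) also follows from Proposition 10, using monotonicity when $\sigma=1$.

*Upper bound in (c).* Explore $\mathcal C$ one bulk cluster at a time, starting a new one whenever an open $H$-edge leads to a new vertex. Conditionally on the past, the size of each new bulk cluster is stochastically dominated by that of a homogeneous cluster at density $p$. The latter has an exponential moment. For small $a>0$, Chernoff's bound therefore gives
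$$P(|\mathcal C|\ge n,\ |\mathcal C\cap H|\le an)\le e^{-cn}.$$
Combine this with (9).

*Lower bound in (c).* We use the method of [ADS]. Let $\theta'=P(0\leftrightarrow\infty\text{ in }\mathbb S)>0$. Put $V=[-r,r]^s\times[-L,L)^{d-s}$, and let
$$\Sigma=\{x\in V:\max_{i\le s}|x_i|=r\}.$$
The set $\Sigma$ is connected and contains $O(r^{s-1})$ edges. Each vertex of $H\cap V$ is connected to $\Sigma$ in $V$ with probability at least $\theta'$. So, with probability at least $\theta'/2$, at least $\theta'r^s/2$ vertices are connected to $\Sigma$ in $V$. Require also that $0\leftrightarrow\Sigma$ in $V$ and that all edges of $\Sigma$ be open. Harris's inequality gives
$$P(\text{the cluster of }0\text{ in }V\text{ has at least }\theta'r^s/2\text{ vertices})\ge e^{-Cr^{s-1}}. \tag{11}$$

For $x\in V$, consider the event that an open path from $x$, using no edge contained in $V$, leaves the column $[-r,r]^s\times\mathbb Z^{d-s}$. Inside the column such a path uses only bulk edges. If $\max_{i\le s}|x_i|=r-j$, its probability is therefore at most $\min(1-c,Ce^{-cj})$.

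There are $O(r^{s-1})$ vertices for each $j$. By Harris's inequality, with probability at least $e^{-Cr^{s-1}}$ none of these events occurs. This is independent of the event in (11). It confines $\mathcal C$ to the column, so $\mathcal C\cap H$ is finite and $\mathcal C$ is almost surely finite. Taking $r$ of order $n^{1/s}$ finishes the proof. ∎

## 5. Proof of Theorem 3

For large $s$ we prove a triangle bound for the inhomogeneous model, up to its critical curve. The argument is a bootstrap based on the differential inequalities of Aizenman and Newman [AN]; a different bootstrap from such inequalities appears in [DMPS]. Ours is closed by a gain in the Hausdorff–Young inequality.

### 5.1 A Fourier inequality

Integrals over tori, and norms of Fourier transforms, use normalised Haar measure. Let $D$ be the simple random walk kernel on $\mathbb Z^s$, so that $\hat D(\xi)=s^{-1}\sum_i\cos\xi_i$.

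The Hausdorff–Young inequality gives $\|\hat f\|_4\le\|f\|_{4/3}$. We use its stability on $\mathbb Z$ ([CC, Theorem 1.3]; see also [ET]): if $\|f\|_{4/3}=1$ and $\|\hat f\|_4$ is sufficiently close to $1$, then $\|f\|_\infty$ is arbitrarily close to $1$.

**Lemma 11.** There are $\beta_s\to0$ such that every $f\in\ell^1(\mathbb Z^s)$ satisfies
$$\int\hat D^2|\hat f|^4\le\beta_s\|f\|_{4/3}^4\le\beta_s\|f\|_1^2\|f\|_2^2.$$

*Proof.* The second inequality is Hölder's. Fix $\lambda\in(0,1)$, and first consider $f$ on $\mathbb Z$ with $\|f\|_{4/3}=1$. If $\|f\|_\infty$ is close to $1$, then $f$ is close in $\ell^{4/3}$ to a point mass of modulus one, so $|\hat f|$ is close to $1$ in $L^4$. By stability there is thus $\kappa>0$ such that
$$\int|\hat f|^4\ge1-\kappa\quad\Longrightarrow\quad\int|\hat f|^4\cos\xi\le\lambda/2.$$

Put $b=\min(\kappa,\lambda/2)$. If $\int|\hat f|^4\ge1-\kappa$, then $\int|\hat f|^4e^{b\cos\xi}\le1+b\lambda/2+b^2\le e^{b\lambda}$. Otherwise this integral is at most $e^b(1-\kappa)\le1$. Hence, for all $f\in\ell^{4/3}(\mathbb Z)$,
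$$\int|\hat f|^4e^{b\cos\xi}\le e^{b\lambda}\|f\|_{4/3}^4.$$

Apply this one coordinate at a time, interchanging norms by Minkowski's inequality, as permitted by $4/3\le4$. On $\mathbb Z^s$ we obtain
$$\int|\hat f|^4e^{bs\hat D}\le e^{bs\lambda}\|f\|_{4/3}^4.$$
Thus the integral of $|\hat f|^4$ over $\{\hat D>2\lambda\}$ is at most $e^{-bs\lambda}\|f\|_{4/3}^4$. Replacing $f(x)$ by $(-1)^{\sum x_i}f(x)$ gives the same bound over $\{\hat D<-2\lambda\}$. So the first inequality holds with constant $4\lambda^2+2e^{-bs\lambda}$. Let $s\to\infty$ and then $\lambda\to0$. ∎

### 5.2 Input from homogeneous percolation

Let $G(x,y)=P_{p,p}(x\leftrightarrow y)$. For all sufficiently large $d$, we use the following results of the lace expansion [HS].

First, for $p_c/2\le p<p_c$ and absolute constants $c_1,C_1>0$ [HHS, Theorem 1.1],
$$c_1\le\hat G(\xi)\Big(\frac1{\chi(p,p)}+1-\frac1d\sum_{i=1}^d\cos\xi_i\Big)\le C_1. \tag{12}$$
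Second, $\chi(p,p)\asymp(p_c-p)^{-1}$ and $\theta(p_c,p_c)=0$ [HS]. Third, by [Ha],
$$P_{p_c,p_c}(0\leftrightarrow x)\le C(1+\|x\|_\infty)^{2-d}. \tag{13}$$

The integral of $(1-d^{-1}\sum_i\cos\xi_i)^{-24}$ is finite for $d=49$. For larger $d$ it is no greater, by Jensen's inequality applied to the average over sets of $49$ coordinates. So $\|\hat G\|_{24}$ is bounded by an absolute constant.

Products of kernels will denote matrix products. Restricting a convolution kernel to $H$ integrates its Fourier transform over the last $d-s$ variables, which does not increase $L^q$ norms. Thus there is an absolute constant $M\ge1$ with
$$\|\widehat{G|_H}\|_{16}\le M,\qquad\|\widehat{G^j|_H}\|_8\le M\quad(j=1,2,3). \tag{14}$$

### 5.3 The bootstrap

Fix $p\in[p_c/2,p_c)$. Parametrise $\sigma\ge p$ by
$$1-\sigma(t)=(1-p)e^{-t/(2s)},\qquad t\ge0.$$
Equivalently, start with homogeneous percolation and add an *extra edge* parallel to each $H$-edge, open with probability $1-e^{-t/(2s)}\le t/(2s)$. Define $t_c$ by $\sigma(t_c)=\sigma^*(p)$, and put
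$$G_t(x,y)=P_{p,\sigma(t)}(x\leftrightarrow y),\qquad T_t=G_t|_{H\times H},\qquad\chi_t=\sum_{y\in H}T_t(0,y).$$
Then $T_t$ is a symmetric convolution kernel on $H$, and $\chi_t\ge1$. Extend $D$ by zero outside $H\times H$.

**Proposition 12.** There is an absolute constant $s_0$ such that, whenever $d>s\ge s_0$,
$$\frac1{\chi_0}\le t_c\le\frac2{\chi_0},\qquad\chi_t\le\frac2{t_c-t}\quad(0\le t<t_c).$$

*Proof.* Decomposing a self-avoiding path at its extra edges and using BK gives $\chi_t\le\sum_{j\ge0}t^j\chi_0^{j+1}$. Finite $\chi_t$ excludes percolation, so $t_c\ge1/\chi_0$. Decomposing at the first or last extra edge gives
$$G_t\le G+tGDG_t,\qquad G_t\le G+tG_tDG. \tag{15}$$
Combining these,
$$G_t\le G+GWG,\qquad\text{where }W=tD+t^2DT_tD. \tag{16}$$

By Theorem 1 and [IJM], $|\mathcal C|$ has an exponential tail, uniformly on compact subintervals of $[0,t_c)$. So Russo's formula passes to infinite volume, $t\mapsto T_t$ is continuously differentiable in $\ell^1(H)$, and
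$$\partial_tT_t(0,y)=\sum_{u,v}D(u,v)\,P(0\leftrightarrow u,\ v\leftrightarrow y,\ 0\not\leftrightarrow y). \tag{17}$$
By BK, $\partial_tT_t\le T_tDT_t$ pointwise.

Assume, on an interval starting at $0$ and contained in $[0,\min(t_c,2/\chi_0))$, that
$$\|\hat T_t\|_8\le6M^2. \tag{18}$$
We show that the bound then holds there with $5M^2$.

*Step 1: the open triangle is small.* Put $\nabla_t=(DG_t^3)(0,0)$. Since $t\le2$, (18) gives $\|\hat W\|_8\le26M^2$. Expand $(G+GWG)^3$ into eight terms. The restriction of each term to $H$ is a convolution of at most seven kernels, each equal to $W$ or to $G^j|_H$ with $j\le3$. By (14), (16) and Hölder's inequality,
$$\nabla_t\le8(26M^2)^7\|\hat D\|_8\le8(26M^2)^7(2s)^{-1/8}.$$
This is at most $1/18$ for large $s$.

*Step 2: the susceptibility grows quickly.* Condition on the cluster $X$ of $v$ in (17). When $y\in X$, the remaining requirement is a connection from $0$ to $u$ avoiding $X$. By BK, its probability is at least
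$$G_t(0,u)-\sum_{z\in X}G_t(0,z)G_t(z,u).$$
Applying the tree-graph inequality to $P(v\leftrightarrow y,\,v\leftrightarrow z)$, we see that the probability in (17) is at least
$$G_t(0,u)G_t(v,y)-\sum_{z,w\in\mathbb Z^d}G_t(0,z)G_t(z,u)G_t(v,w)G_t(w,z)G_t(w,y).$$
Multiply by $D(u,v)$, sum over $u,v,y\in H$, and translate $u$ to the origin. This gives
$$\chi_t'\ge\chi_t^2-\Big(\sup_z\sum_{y\in H}G_t(z,y)\Big)^2\nabla_t.$$
Since $\hat G\ge0$, Fourier inversion gives $\sum_{y\in H}G(z,y)\le\chi_0$ for every $z$. By (15), the supremum above is at most $\chi_0(1+t\chi_t)\le3\chi_t$. Step 1 now yields
$$\chi_t'\ge\chi_t^2/2. \tag{19}$$

*Step 3: Fourier norms grow slowly.* For even $q$ we have $\|\hat T_t\|_q^q=T_t^q(0,0)$. The pointwise bound $\partial_tT_t\le T_tDT_t$ therefore gives $\partial_t\|\hat T_t\|_q^q\le q\int\hat D\,\hat T_t^{q+1}$. By Hölder's inequality,
$$\partial_t\|\hat T_t\|_q\le\|\hat D\,\hat T_t^2\|_q. \tag{20}$$
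Apply Lemma 11 to the eighth convolution power of $T_t$. Since $|\hat D|\le1$,
$$\int\hat D^{16}\,\hat T_t^{32}\le\beta_s\,\chi_t^{16}\,\|\hat T_t\|_{16}^{16}.$$
Take $s$ large enough that $\beta_s^{1/16}\le1/8$. Then (19) and (20) give
$$\partial_t\log\|\hat T_t\|_{16}\le\chi_t/8\le\tfrac14\,\partial_t\log\chi_t.$$
Hence $\|\hat T_t\|_{16}\le M(\chi_t/\chi_0)^{1/4}$. Using (20) with $q=8$, and (19) again,
$$\partial_t\|\hat T_t\|_8\le\|\hat T_t\|_{16}^2\le M^2(\chi_t/\chi_0)^{1/2}\le2M^2\chi_0^{-1/2}\chi_t^{-3/2}\chi_t'.$$
Integrating gives $\|\hat T_t\|_8\le M+4M^2/\chi_0\le5M^2$, as claimed.

*Conclusion.* The bound (18) is strict at $t=0$. By continuity, (18) and (19) hold throughout $[0,\min(t_c,2/\chi_0))$. There $(1/\chi_t)'\le-1/2$. Since $1/\chi_t>0$ for all $t<t_c$, this forces $t_c\le2/\chi_0$. Integrating from $t$ towards $t_c$ gives $1/\chi_t\ge(t_c-t)/2$. ∎

### 5.4 Completion of the proof

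Take $d_0\ge2s_0+4$ large enough for the results quoted in Section 5.2. Put
$$\bar\sigma=\lim_{p\uparrow p_c}\sigma^*(p).$$
Since $\theta(p_c,p_c)=0$, we have $p_c\le\sigma^*(p_c)\le\bar\sigma<1$.

*Proof of Theorem 3(b).* Put $p=p_c-\varepsilon$. By Proposition 12, $\sigma^*(p)-p\asymp1/\chi_0$. By (12),
$$\chi_0=\int_{[-\pi,\pi]^{d-s}}\hat G(0,\xi)\,\frac{d\xi}{(2\pi)^{d-s}}\asymp\int_{[-\pi,\pi]^{d-s}}\frac{d\xi}{\varepsilon+\|\xi\|_2^2}.$$
This has order $\varepsilon^{-1/2}$ if $d-s=1$, and order $\log(1/\varepsilon)$ if $d-s=2$. In both cases $\varepsilon=o(1/\chi_0)$, which gives the stated estimates. They imply $\bar\sigma=p_c$, and hence $\sigma^*(p_c)=p_c$. ∎

*Proof of Theorem 3(a).* It suffices to prove $\theta(p_c,\bar\sigma)=0$. This gives $\sigma^*(p_c)=\bar\sigma$, and Theorem 1 gives continuity elsewhere.

*Case $s<s_0$.* Here $d\ge2s+4$. At $p=p_c$, BK and (13) give
$$\pi(r)\le Cr^{2-d}\sum_{z\in\partial\Lambda_r}\big(1+\operatorname{dist}(z,H)\big)^{s+2-d}\le Cr^{s+3-d}.$$
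Bulk clusters are finite, so (E) holds at $p_c$. If $\theta(p_c,\bar\sigma)>0$, Proposition 10 gives percolation at some $p<p_c$ and $\sigma<\bar\sigma\le\sigma^*(p)$. This is a contradiction.

*Case $s\ge s_0$.* We may assume $\bar\sigma>p_c$. Fix $\sigma\in[p_c,\bar\sigma)$. Since $dt/d\sigma\ge2s$, Proposition 12 gives
$$E_{p,\sigma}|\mathcal C\cap H|\le\frac1{s(\bar\sigma-\sigma)}\qquad(p_c/2\le p<p_c).$$
Connection probabilities are lower semicontinuous in the parameters, so this also holds at $p=p_c$. In particular $\theta(p_c,\sigma)=0$.

We finish with the entropy method of [DM, Hu]. Explore $\mathcal C$ one edge at a time, for at most $n$ steps. At most $2s|\mathcal C\cap H|$ of the queried edges are $H$-edges. By the chain rule, the relative entropy of the exploration under $P_{p_c,\sigma}$ with respect to $P_{p_c,\bar\sigma}$ is at most
$$2s\,E_{p_c,\sigma}|\mathcal C\cap H|\cdot\frac{(\bar\sigma-\sigma)^2}{\bar\sigma(1-\bar\sigma)}\le C(\bar\sigma-\sigma).$$
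Apply Pinsker's inequality to the event that the exploration has not finished after $n$ steps, and let $n\to\infty$. This gives
$$\theta(p_c,\bar\sigma)\le\theta(p_c,\sigma)+C\sqrt{\bar\sigma-\sigma}=C\sqrt{\bar\sigma-\sigma}.$$
Letting $\sigma\uparrow\bar\sigma$ completes the proof. ∎
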